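\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{url}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Sharp Slicing for Voronoi Cells and\\ Minkowski's Conjecture up to Dimension 36}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that in dimensions $n\leq36$ the cube has the largest isotropic
constant among all Voronoi cells of lattices. As a consequence,
Minkowski's conjecture on the product of $n$ inhomogeneous linear forms
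holds for $n\leq36$, together with its equality case. It was previously
known for $n\leq10$. The proof is deterministic and involves no computer
search. It rests on an inequality between the covariance of a Voronoi
cell and the second moment of a hyperplane section of the lattice, and on
a spectral estimate for the flat torus.
\end{abstract}

\section{Introduction}

Let $K\subseteq\R^n$ be a convex body and let $X$ be uniformly
distributed in $K$. The isotropic constant of $K$ is the affine invariant
\[
    L_K=\frac{\det\Cov(X)^{1/(2n)}}{|K|^{1/n}}.
\]
Bourgain asked whether these numbers are bounded independently of the
dimension. Klartag and Lehec \cite{KL} showed that they are. Further
proofs were found by Bizeul \cite{Bizeul} and by Brazitikos \cite{Braz},
whose argument follows the covariance along a deterministic quadratic
perturbation of the measure. More recently, the sharp bound for general
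bodies, attained by the simplex, was announced in \cite{OpenAI}.

For centrally symmetric bodies the sharp bound is still open. The
conjecture is that the cube is extremal:
\begin{equation}\label{eq:conj}
    L_K\leq\frac1{\sqrt{12}}.
\end{equation}
The best general estimates that we know of are due to Kipp and E.~Milman
\cite{KM}. They prove $L_K<1/e$, and they report that numerical
optimization of their method comes within $1.5\%$ of \eqref{eq:conj}.

One reason to want the exact constant comes from number theory. A
classical conjecture of Minkowski states that for every lattice
$\Lambda\subseteq\R^n$ and every $y\in\R^n$ there is $v\in\Lambda$ with
\begin{equation}\label{eq:Mink}
    \prod_{i=1}^n|y_i-v_i|\leq2^{-n}\det\Lambda .
\end{equation}
Minkowski proved this for $n=2$. The cases $n=3,4,5,6$ are due to Remak,
Dyson, Skubenko and McMullen, respectively; see \cite{McM}. Hans-Gill,
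Raka and Sehmi treated $n=7,8$, and Kathuria and Raka treated $n=9,10$;
see \cite{KR} and the references there. To our knowledge no larger
dimension was known. The proofs for $6\leq n\leq10$ pass through a
conjecture of Woods on well-rounded lattices, which is false for
$n\geq24$ \cite{RSW,CX}.

Shapira and Weiss \cite{SW} proposed to work with stable lattices
instead. A lattice is \emph{stable} if it has determinant $1$ and all its
nonzero sublattices, of any rank, have determinant at least $1$. By the
work of Regev and Stephens-Davidowitz \cite{RSD} and of Magazinov
\cite{Mag}, inequality \eqref{eq:conj} for the Voronoi cells
\[
    V(\Lambda)=\{y: |y|\leq|y-v|\ \text{for all }v\in\Lambda\}
\]
would imply Minkowski's conjecture. The purpose of this paper is to prove
both statements up to dimension $36$.

\begin{theorem}\label{thm:slicing}
For every lattice $\Lambda\subseteq\R^n$ with $n\leq36$,
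\[
    L_{V(\Lambda)}\leq\frac1{\sqrt{12}}.
\]
Equality holds if and only if $\Lambda$ has an orthogonal basis.
\end{theorem}

\begin{theorem}\label{thm:Mink}
Minkowski's conjecture holds for $n\leq36$. Moreover, $v$ can be chosen
so that \eqref{eq:Mink} is strict, unless $\Lambda=D\Z^n$ and
$y\in D(\frac12,\ldots,\frac12)+\Lambda$ for a positive diagonal matrix
$D$.
\end{theorem}

Both theorems follow from a sharp bound on the second moment
\[
    m(\Lambda)=\frac1{|V(\Lambda)|}\int_{V(\Lambda)}|y|^2\,dy,
\]
which is the mean of $\dist(\cdot,\Lambda)^2$ over the torus
$\R^n/\Lambda$.

\begin{theorem}\label{thm:main}
Every stable lattice $\Lambda$ of rank $n\leq36$ satisfies
$m(\Lambda)\leq n/12$, with equality only if $\Lambda$ is isometric to
$\Z^n$.
\end{theorem}

We shall see that such a lattice then has covering radius at most
$\sqrt n/2$, which is the bound sought in \cite{SW}. We do not prove
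\eqref{eq:conj} for general symmetric bodies, and our argument does not
settle the three theorems for $n>36$.

The proof begins as in \cite{SW,RSD}. One maximizes $m$ over the stable
lattices of rank $n$. A maximizer either splits into two stable lattices
of smaller rank or has an isotropic Voronoi cell. At this point
\cite{RSD} invokes the slicing conjecture. We use a new induction on the
dimension instead. If $k$ is a primitive vector of the dual lattice
$\Lambda^*$ and $X$ is uniform in $V(\Lambda)$, we show that
\begin{equation}\label{eq:layer}
    m(\Lambda)+\frac{\E\langle X,k\rangle^2}{|k|^2}
    \leq
    m(\Lambda\cap k^\perp)+\frac1{6|k|^2}.
\end{equation}
Rounding to the nearest lattice hyperplane gives only
$m(\Lambda)\leq m(\Lambda\cap k^\perp)+1/(12|k|^2)$, and an induction
based on that bound loses as soon as $|k|>1$. Inequality \eqref{eq:layer}
turns the variance of the cell in the direction $k$ into a gain, and at
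an isotropic maximizer this variance is at least $1/12$. We deduce that
the dual of a smallest counterexample, in any dimension, has no nonzero
vector with $|k|^2\leq9/2$. The torus of such a lattice has a large
spectral gap, which for $n\leq36$ is incompatible with
$m(\Lambda)\geq n/12$.

\section{Preliminaries}

Voronoi cells, determinants and dual lattices are always taken in the
linear span of the lattice. We write $\lambda_1(\Lambda)$ for the length
of a shortest nonzero vector.

\paragraph{Sublattices and quotients.}
A sublattice $\Gamma\subseteq\Lambda$ with span $E$ is \emph{primitive}
if $\Gamma=\Lambda\cap E$. We then identify $\Lambda/\Gamma$ with the
orthogonal projection of $\Lambda$ onto $E^\perp$. One has
\begin{equation}\label{eq:duals}
    \det\Lambda=\det\Gamma\cdot\det(\Lambda/\Gamma),
    \qquad
    (\Lambda/\Gamma)^*=\Lambda^*\cap E^\perp .
\end{equation}
In particular, $\det(\Lambda\cap k^\perp)=|k|\det\Lambda$ for every
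primitive $k\in\Lambda^*$.

The product $V(\Gamma)\times V(\Lambda/\Gamma)$ is a fundamental domain
for $\Lambda$, up to a null set. Since $|y|\geq\dist(y,\Lambda)$, with
equality exactly on $V(\Lambda)$, we get
\begin{equation}\label{eq:split}
    m(\Lambda)\leq m(\Gamma)+m(\Lambda/\Gamma),
\end{equation}
with equality only if $V(\Lambda)=V(\Gamma)\times V(\Lambda/\Gamma)$.
If $X$ is uniform in $V(\Lambda)$, then $P_{E^\perp}X$ is uniform modulo
$\Lambda/\Gamma$, so that $\E|P_{E^\perp}X|^2\geq m(\Lambda/\Gamma)$.
Subtracting this from \eqref{eq:split} gives
\begin{equation}\label{eq:partial}
    \E|P_EX|^2\leq m(\Gamma).
\end{equation}
Every facet of $V(\Lambda)$ bisects a lattice vector. Hence, if
$V(\Lambda)$ is a rectangular box, its edge vectors belong to $\Lambda$,
and comparing determinants shows that they form a basis.

\paragraph{Stable lattices.}
The following facts are standard; see \cite{Gray,RSD}. The stable
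lattices in $\R^n$ form a compact set, on which $m$ is continuous. Call a
stable lattice \emph{strictly stable} if all its sublattices of rank
$1,\ldots,n-1$ have determinant greater than $1$. This is an open
condition among lattices of determinant $1$. A stable lattice that is not
strictly stable has a primitive sublattice $\Gamma$ of rank between $1$
and $n-1$ such that $\Gamma$ and $\Lambda/\Gamma$ are both stable.

Every lattice $\Gamma$ has a \emph{canonical filtration}
\[
    \{0\}=\Gamma_0\subset\Gamma_1\subset\cdots\subset\Gamma_\ell=\Gamma
\]
by primitive sublattices, in which $\Gamma_i/\Gamma_{i-1}$ is $s_i$ times
a stable lattice of rank $n_i$, and $0<s_1<\cdots<s_\ell$. Thus
$\det\Gamma=\prod_is_i^{n_i}$. If the conclusion of
Theorem~\ref{thm:main} holds in all ranks up to that of $\Gamma$, then
repeated use of \eqref{eq:split} gives
\begin{equation}\label{eq:filtration}
    12\,m(\Gamma)\leq\sum_{i=1}^\ell n_is_i^2,
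\end{equation}
with equality only if $V(\Gamma)$ is a rectangular box.

For Theorem~\ref{thm:Mink} we need a theorem of Solan \cite{Solan}: for
every lattice $\Lambda\subseteq\R^n$ of determinant $1$ there is a
positive diagonal matrix $D$ of determinant $1$ such that $D\Lambda$ is
stable.

\paragraph{Two classical estimates.}
Blichfeldt \cite{Bli} proved that every lattice $M$ of rank $d$ satisfies
\begin{equation}\label{eq:Bli}
    \lambda_1(M)^2\leq
    \frac2\pi\Bigl[\bigl(1+\tfrac d2\bigr)!\cdot\det M\Bigr]^{2/d},
\end{equation}
where factorials of half-integers are defined by the gamma function.

Let $j_\nu$ be the first positive zero of the Bessel function $J_\nu$,
so that $j_{n/2-1}^2$ is the first Dirichlet eigenvalue of the unit ball
of $\R^n$. Qu and Wong \cite{QW} proved that for $\nu>0$,
\begin{equation}\label{eq:QW}
    j_\nu<\nu+a\Bigl(\frac\nu2\Bigr)^{1/3}
    +\frac{3a^2}{20}\Bigl(\frac\nu2\Bigr)^{-1/3},
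\end{equation}
where $-a=-2.338107\ldots$ is the first zero of the Airy function.

\section{The layer inequality}

The vector $k$ splits $\Lambda$ into parallel layers. Along a line
perpendicular to them, each layer contributes a parabola to the squared
distance from the lattice. We compute the moments of the Voronoi cell
from the lower envelope of these parabolas.

\begin{lemma}\label{lem:layer}
Let $\Lambda\subseteq\R^n$ be a lattice, $n\geq2$, and let $X$ be uniform
in $V(\Lambda)$. Then \eqref{eq:layer} holds for every primitive
$k\in\Lambda^*$.
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:layer} are homogeneous of degree two under
dilations of $\Lambda$, so we may assume that $|k|=1$. Put
$\Gamma=\Lambda\cap k^\perp$ and $W=V(\Gamma)$. Since $k$ is primitive,
there is $w\in k^\perp$ with $w+k\in\Lambda$, and
\[
    \Lambda=\bigcup_{j\in\Z}\bigl(\Gamma+jw+jk\bigr).
\]
For $y\in k^\perp$ set $c_j(y)=\dist(y-jw,\Gamma)^2$. These functions are
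uniformly bounded, and for $u\in\R$,
\begin{equation}\label{eq:envelope}
    \dist(y+uk,\Lambda)^2=\min_{j\in\Z}\bigl[(u-j)^2+c_j(y)\bigr].
\end{equation}
We have $V(\Lambda)\subseteq W+\R k$ and $|V(\Lambda)|=|W|$, where $|W|$
is the $(n-1)$-dimensional volume. For $y\in W$ we have $c_0(y)=|y|^2$.
Hence $y+uk$ belongs to $V(\Lambda)$ exactly when the minimum in
\eqref{eq:envelope} is attained at $j=0$.

For fixed $y$, write the largest convex minorant of the sequence
$(j^2+c_j(y))_{j\in\Z}$ as $(j^2+b_j(y))_{j\in\Z}$. The sequence $(j^2)$
is one convex minorant, so $0\leq b_j\leq c_j$. Define
\[
    \delta_j=\frac{b_{j+1}-b_j}{2},
    \qquad
    I(y)=\Bigl[\delta_{-1}(y)-\frac12,\ \delta_0(y)+\frac12\Bigr].
\]
The endpoints of $I(y)$ are half the slopes of the minorant to the left
and to the right of $j=0$.

Fix $y\in W$. The point $y+uk$ lies in $V(\Lambda)$ if and only if
\[
    c_0(y)+2uj\leq j^2+c_j(y)\qquad\text{for all }j\in\Z.
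\]
If $b_0(y)=c_0(y)$, this says that the line on the left supports the
convex minorant at $0$, which means $u\in I(y)$. If $b_0(y)<c_0(y)$,
there is no such $u$, since the line would be a convex minorant exceeding
$b_0(y)$ at $0$. In that case $I(y)$ is a single point, for otherwise the
minorant could be raised slightly at $0$ and remain convex.

Thus, up to a null set, the chord of $V(\Lambda)$ over $y$ is $I(y)$.
Moreover, $|y|^2=b_0(y)$ whenever this chord has positive length. Taking
expectations over a uniform point of $W$, we obtain
\begin{align}
    \E\langle X,k\rangle^2
    &=\frac13\,\E\Bigl[\bigl(\delta_0+\tfrac12\bigr)^3
        -\bigl(\delta_{-1}-\tfrac12\bigr)^3\Bigr],
    \label{eq:vert}\\
    \E|P_{k^\perp}X|^2
    &=\E\bigl[(1+\delta_0-\delta_{-1})\,b_0\bigr].
    \label{eq:hor}
\end{align}

We now use translation invariance. The functions $b_j$ are bounded,
measurable and $\Gamma$-periodic. Also $b_{j+1}(y)=b_j(y-w)$, because
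$c_{j+1}(y)=c_j(y-w)$ and taking the convex minorant commutes with adding
an affine function. Translation by $w$ preserves the uniform measure on
$k^\perp/\Gamma$. Therefore $(\delta_{-1},b_0)$ and $(\delta_0,b_1)$ have
the same distribution, and \eqref{eq:vert} and \eqref{eq:hor} become
\begin{align*}
    \E\langle X,k\rangle^2
    &=\frac13\,\E\Bigl[\bigl(\delta_0+\tfrac12\bigr)^3
        -\bigl(\delta_0-\tfrac12\bigr)^3\Bigr]
    =\E\delta_0^2+\frac1{12},\\
    \E|P_{k^\perp}X|^2
    &=\E b_0+\E\bigl[\delta_0(b_0-b_1)\bigr]
    =\E b_0-2\,\E\delta_0^2 .
\end{align*}
Adding twice the first identity to the second eliminates $\delta_0$:
\[
    m(\Lambda)+\E\langle X,k\rangle^2
    =\E b_0+\frac16
    \leq\E c_0+\frac16
    =m(\Gamma)+\frac16 . \qedhere
\]
\end{proof}

\section{A universal gap for the dual lattice}

We next apply Lemma~\ref{lem:layer} to an extremal lattice. The first
assertion below holds in every dimension.

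\begin{proposition}\label{prop:gap}
Let $n\geq2$, and assume that the conclusion of Theorem~\ref{thm:main}
holds in all ranks smaller than $n$. Suppose that $\Lambda$ maximizes $m$
among the stable lattices of rank $n$ and is strictly stable. Then
\[
    \lambda_1(\Lambda^*)^2>4.5
    \qquad\text{and}\qquad n\geq24.
\]
If in addition $n\leq36$, then $\lambda_1(\Lambda^*)^2>4.54$.
\end{proposition}

\begin{proof}
Let $X$ be uniform in $V(\Lambda)$. We first recall why $X$ is isotropic;
see \cite{ZF,RSD}. For a symmetric matrix $H$ of trace zero,
\[
    m(e^{tH}\Lambda)=\E\min_{v\in\Lambda}|e^{tH}(X-v)|^2 .
\]
The minimum is Lipschitz in $t$ near $0$, uniformly in $X$. If $X$ is an
interior point of the cell, the minimum is attained at $v=0$ for all
small $t$. By dominated convergence, the derivative at $t=0$ equals
$2\E\langle HX,X\rangle$. The lattice $e^{tH}\Lambda$ is stable for small
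$t$, so this derivative vanishes for every $H$. Hence
\begin{equation}\label{eq:iso}
    \Cov(X)=\sigma^2\Id,
    \qquad
    \sigma^2=\frac{m(\Lambda)}n\geq\frac{m(\Z^n)}n=\frac1{12}.
\end{equation}

Let $k$ be a shortest nonzero vector of $\Lambda^*$, and put
\[
    x=|k|^2,\qquad \Gamma=\Lambda\cap k^\perp .
\]
Then $(\det\Gamma)^2=x$, and $x>1$ by strict stability. Take the
canonical filtration of $\Gamma$, with the notation of the previous
sections, and let $r=n_\ell$ and $s=s_\ell$. Since
$\det\Gamma_1\geq1$, we have
\[
    1\leq s_1<\cdots<s_\ell,
    \qquad
    \sum_in_i=n-1,
    \qquad
    \sum_in_i\log s_i^2=\log x .
\]
In particular,
\begin{equation}\label{eq:slopes}
    x^{1/(n-1)}\leq s^2\leq x^{1/r}.
\end{equation}
We shall derive two conditions on the pair $(x,r)$.

By \eqref{eq:iso}, Lemma~\ref{lem:layer} and \eqref{eq:filtration},
\[
    n+1\leq12(n+1)\sigma^2
    \leq12\,m(\Gamma)+\frac2x
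    \leq n-1+\sum_in_i(s_i^2-1)+\frac2x .
\]
Each $\log s_i^2$ lies in $[0,\frac1r\log x]$. Convexity of the
exponential on this interval gives
\[
    s_i^2-1\leq\frac{r(x^{1/r}-1)}{\log x}\,\log s_i^2 .
\]
Summing over $i$, we arrive at the first condition:
\begin{equation}\label{eq:first}
    F_r(x):=r\bigl(x^{1/r}-1\bigr)+\frac2x\ \geq\ 2 .
\end{equation}

For the second condition, consider $M=(\Lambda/\Gamma_{\ell-1})^*$. By
\eqref{eq:duals}, this is a sublattice of $\Lambda^*$ of rank $r+1$, and
\[
    (\det M)^2=(\det\Gamma_{\ell-1})^2=xs^{-2r}.
\]
Since $\lambda_1(M)^2\geq x$, Blichfeldt's inequality \eqref{eq:Bli}
yields
\[
    x^{r+1}\leq\Bigl(\frac2\pi\Bigr)^{r+1}
    \Bigl[\bigl(\tfrac{r+3}2\bigr)!\Bigr]^2xs^{-2r}.
\]
Together with \eqref{eq:slopes}, this gives
\begin{equation}\label{eq:second}
    x<x^{n/(n-1)}\leq xs^2\leq
    Y_r:=\Bigl(\frac2\pi\Bigr)^{1+1/r}
    \Bigl[\bigl(\tfrac{r+3}2\bigr)!\Bigr]^{2/r}.
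\end{equation}

Two elementary observations reduce the comparison of \eqref{eq:first} and
\eqref{eq:second} to a few evaluations. First, $F_r(x)$ is nonincreasing
in $r$ and convex in $\log x$, and $F_r(1)=2$. Hence
\begin{equation}\label{eq:Fmono}
    F_q(\xi)<2
    \quad\Longrightarrow\quad
    F_r(x)<2\ \text{ for all } r\geq q \text{ and } 1<x\leq\xi .
\end{equation}
Second, $r\log Y_r$ is convex in $r$, by the log-convexity of the gamma
function. The sublevel sets of $r\mapsto Y_r$ are therefore intervals,
and $Y_r\leq\max(Y_1,Y_q)$ for $1\leq r\leq q$. Here $Y_1=16/\pi^2<1.63$.
Direct evaluation gives the following table.
\[
\begin{array}{c|c|c}
    \text{range of }r & \text{bound for }Y_r & \text{value of }F\\ \hline
    1\leq r\leq4   & Y_4<1.94    & F_1(1.94)<1.971\\
    5\leq r\leq15  & Y_{15}<3.41 & F_5(3.41)<1.977\\
    16\leq r\leq22 & Y_{22}<4.31 & F_{16}(4.31)<1.994
\end{array}
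\]
In each of the three ranges, \eqref{eq:second} and \eqref{eq:Fmono}
contradict \eqref{eq:first}. Thus $r\geq23$, and so $n\geq24$. Since
$F_{23}(4.5)<1.999$, it follows from \eqref{eq:first} and
\eqref{eq:Fmono} that $x>4.5$.

Finally, suppose that $n\leq36$. By \eqref{eq:second},
\[
    Y_r>4.5^{36/35}>4.697,
    \qquad\text{whereas}\qquad
    Y_{25}<4.692 .
\]
Hence $r\geq26$. Since $F_{26}(4.54)<1.999$, we conclude that $x>4.54$.
\end{proof}

\section{A spectral estimate and the completion of the proof}

It remains to show that a lattice with a large second moment has a short
dual vector. The use of Dirichlet eigenfunctions for such a purpose is
familiar from the work of Yudin \cite{Yudin} and of Friedman and Tillich
\cite{FT} on covering radii. We need a version for the mean square
distance.

\begin{lemma}\label{lem:spectral}
Every lattice $\Lambda\subseteq\R^n$ satisfies
\[
    2\pi\,\lambda_1(\Lambda^*)\sqrt{m(\Lambda)}\leq j_{n/2-1}+1 .
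\]
\end{lemma}

\begin{proof}
In this proof, expectations are taken with respect to the uniform
probability measure on $\R^n/\Lambda$. The first nonzero eigenvalue of
the Laplacian on this torus is $\kappa=4\pi^2\lambda_1(\Lambda^*)^2$. The
function $d=\dist(\cdot,\Lambda)$ is $1$-Lipschitz, and
$\E d^2=m(\Lambda)$.

Fix $z>j_{n/2-1}/\sqrt\kappa$ and set $\eta=j_{n/2-1}^2/z^2<\kappa$. Let
$\varphi(|y|)$ be the first Dirichlet eigenfunction of the ball of radius
$z$, extended by zero. On $[0,z]$ the function $\varphi$ is nonnegative
and nonincreasing, and it satisfies
$(t^{n-1}\varphi')'=-\eta t^{n-1}\varphi$. Consequently, for
$0<\rho\leq z$,
\[
    \int_0^\rho\bigl(\varphi'(t)^2-\eta\varphi(t)^2\bigr)t^{n-1}\,dt
    =\rho^{n-1}\varphi(\rho)\varphi'(\rho)\leq0 .
\]
The cell $V(\Lambda)$ is star-shaped, and $d(y)=|y|$ on it. Integration
in polar coordinates therefore shows that $f=\varphi(d)$ satisfies
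\[
    \E|\nabla f|^2\leq\eta\,\E f^2<\kappa\,\E f^2 .
\]

Now put $g=(d-z)_+$. We claim that $\kappa\,\E g^2\leq\E|\nabla g|^2$.
Otherwise $g$ is nonzero. The products $fg$ and
$\langle\nabla f,\nabla g\rangle$ vanish almost everywhere, so every
nonzero linear combination of $f$ and $g$ would have Rayleigh quotient
smaller than $\kappa$. One such combination has mean zero, which
contradicts the definition of $\kappa$.

Since $|\nabla g|\leq1$ and $d\leq z+g$, the claim gives
\[
    \sqrt{m(\Lambda)}\leq z+\sqrt{\E g^2}\leq z+\frac1{\sqrt\kappa}.
\]
Letting $z$ decrease to $j_{n/2-1}/\sqrt\kappa$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We argue by induction on $n$, the case $n=1$ being immediate. Let
$2\leq n\leq36$, and let $\Lambda$ maximize $m$ among the stable lattices
of rank $n$. Then $m(\Lambda)\geq m(\Z^n)=n/12$.

Suppose that $\Lambda$ is strictly stable. By
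Proposition~\ref{prop:gap}, we have $24\leq n\leq36$ and
$\lambda_1(\Lambda^*)^2>4.54$. Put $\nu=n/2-1\in[11,17]$. The sum of the
last two terms in \eqref{eq:QW} is increasing on this interval, and it is
smaller than $5.174$ at $\nu=17$. Thus $j_\nu+1<n/2+5.174$, and
Lemma~\ref{lem:spectral} gives
\[
    \lambda_1(\Lambda^*)^2
    \leq\frac{3(j_\nu+1)^2}{\pi^2n}
    <\frac{3(n/2+5.174)^2}{\pi^2n}
    \leq\frac{3\cdot23.174^2}{36\pi^2}
    <4.535 .
\]
This is a contradiction.

Hence $\Lambda$ has a primitive sublattice $\Gamma$ such that $\Gamma$
and $\Lambda/\Gamma$ are stable and of smaller rank. By \eqref{eq:split}
and the induction hypothesis, $m(\Lambda)\leq n/12$. So the maximum
equals $n/12$, and equality holds in both steps. It follows that
$V(\Lambda)$ is a product of two unit cubes. Every maximizer is therefore
isometric to $\Z^n$.
\end{proof}

We now remove the stability assumption by rescaling the quotients of the
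canonical filtration.

\begin{proof}[Proof of Theorem~\ref{thm:slicing}]
Let $(\Gamma_i)_{i=0}^\ell$ be the canonical filtration of $\Lambda$, and
let $X$ be uniform in $V(\Lambda)$. Denote by $P_i$ the orthogonal
projection onto the span of $\Gamma_i/\Gamma_{i-1}$, and put
\[
    e_i=n_is_i^2-12\,\E|P_iX|^2 .
\]
The canonical filtration of $\Gamma_i$ consists of
$\Gamma_0,\ldots,\Gamma_i$. Hence \eqref{eq:partial} and
\eqref{eq:filtration} give $e_1+\cdots+e_i\geq0$ for every $i$. The
sequence $s_i^{-2}$ is decreasing, so summation by parts yields
\begin{equation}\label{eq:Abel}
    \sum_{i=1}^\ell s_i^{-2}e_i
    \geq s_\ell^{-2}(e_1+\cdots+e_\ell)\geq0 .
\end{equation}
For $T=\sum_is_i^{-1}P_i$, this says that $\E|TX|^2\leq n/12$. Since
$\det T=1/\det\Lambda$, the body $TV(\Lambda)$ has volume one. By affine
invariance and the arithmetic-geometric mean inequality,
\[
    L_{V(\Lambda)}^2=\det\Cov(TX)^{1/n}
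    \leq\frac1n\,\E|TX|^2\leq\frac1{12}.
\]

If equality holds, then $e_1+\cdots+e_\ell=0$ by \eqref{eq:Abel}. This is
equality in \eqref{eq:filtration} for $\Lambda$. Thus $V(\Lambda)$ is a
rectangular box and $\Lambda$ has an orthogonal basis. The converse is
clear.
\end{proof}

The passage to Minkowski's conjecture follows \cite{SW,RSD,Mag}. It uses
Magazinov's inequality \cite{Mag}
\begin{equation}\label{eq:Mag}
    \dist(y,\Lambda)^2\leq3\,m(\Lambda),\qquad y\in\R^n,
\end{equation}
whose short proof we include. Let $U$ be uniform on the torus, and let
$A$ and $B$ be the representatives of $U+y$ and $U$ in $V(\Lambda)$. Then
$A-B\in y+\Lambda$, while $A+B$ is uniform modulo $\Lambda$. By the
parallelogram law,
\[
    \dist(y,\Lambda)^2+m(\Lambda)
    \leq\E|A-B|^2+\E|A+B|^2
    =4\,m(\Lambda).
\]
In particular, every stable lattice of rank $n\leq36$ has covering radius
at most $\sqrt n/2$.

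\begin{proof}[Proof of Theorem~\ref{thm:Mink}]
The statement is invariant under positive diagonal maps. By Solan's
theorem we may therefore assume that $\Lambda$ is stable. Let $w$ be a
shortest vector of $y+\Lambda$. The arithmetic-geometric mean inequality,
\eqref{eq:Mag} and Theorem~\ref{thm:main} give
\begin{equation}\label{eq:final}
    \prod_{i=1}^n|w_i|
    \leq\Bigl(\frac{|w|^2}n\Bigr)^{n/2}
    \leq\Bigl(\frac{3\,m(\Lambda)}n\Bigr)^{n/2}
    \leq2^{-n}.
\end{equation}
This proves \eqref{eq:Mink}.

Suppose that no lattice point makes \eqref{eq:Mink} strict. Then equality
holds throughout \eqref{eq:final} for every shortest vector $w$ of
$y+\Lambda$. In particular, $\Lambda$ is isometric to $\Z^n$ and
$\dist(y,\Lambda)=\sqrt n/2$, so $y+\Lambda$ has exactly $2^n$ shortest
vectors. Each of them satisfies $|w_i|=1/2$ for all $i$. They therefore
make up the whole set $\{\pm\frac12\}^n$. Their differences generate
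$\Z^n$, and $\det\Lambda=1$, so $\Lambda=\Z^n$ and
$y\in(\frac12,\ldots,\frac12)+\Z^n$.
\end{proof}

\end{document}
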